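\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\D{\mathbb{D}}
\def\Q{\overline{Q}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Limit shapes for dependent first-passage percolation: a sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study first-passage percolation on $\Z^d$, $d\ge2$, with stationary weights that are bounded away from zero and infinity and whose dependence at distance $r$ is at most of order $r^{-\kappa}$.
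H\"aggstr\"om and Meester proved that, without a mixing assumption, every centrally symmetric convex body is a limit shape.
We show that this remains true if and only if $\kappa\le d-1$.
For $\kappa>d-1$, and in particular for all finitely dependent weights, every vertex of the limit shape lies on a coordinate axis. This determines the attainable polytopes and, in the plane, gives differentiability in all other directions.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification:} 60K35 (primary); 60G60, 37A20 (secondary).

\bigskip

\noindent{\bf Keywords:} cocycle, finite dependence, first-passage percolation, heavy tails, limit shape, long-range dependence, random sticks.

\section{Introduction}
\subsection{Model}
Let $d\ge2$. An \emph{environment} is a family $\tau=(\tau_e)$ of random weights on the nearest-neighbour edges of $\Z^d$ with a translation invariant law and with $a\le\tau_e\le b$ for some constants $0<a\le b<\infty$.
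The passage time $T^\circ(x,x')$ is the least total weight of a lattice path from $x$ to $x'$.
If $\tau$ is ergodic, the shape theorem \cite{Boivin} provides a norm $\mu$ on $\R^d$ such that almost surely
$$
T^\circ(0,x)=\mu(x)+o(|x|_1)\qquad\text{as }|x|_1\to\infty .
$$
The unit ball of $\mu$ is the \emph{limit shape}. It belongs to the class $\mathcal S$ of compact convex sets that have non-empty interior and are symmetric about the origin.

We quantify dependence by asking how well disjoint regions can be decoupled.

\begin{defi}\label{def:D}
Let $\kappa>0$. An environment satisfies $(D_\kappa)$ if there is a constant $C$ with the following property. For any finite number of disjoint sets $S_1,\dots,S_n\subset\Z^d$, one can couple $\tau$ with mutually independent environments $\tau^1,\dots,\tau^n$, each distributed as $\tau$, so that
$$
\E|\tau_e-\tau^i_e|\le C\dist(e,\Z^d\setminus S_i)^{-\kappa}
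$$
for all $i$ and all edges $e$ with both endpoints in $S_i$.
\end{defi}

Finitely dependent environments satisfy $(D_\kappa)$ for every $\kappa$. Further examples are listed in Section~\ref{sec:examples}.
Let $\mathcal S_\kappa$ be the set of limit shapes of environments satisfying $(D_\kappa)$.
Our aim is to find the values of $\kappa$ for which $\mathcal S_\kappa=\mathcal S$, and to identify the geometric obstruction that appears for the other values.

\subsection{Related work}
The book by Auffinger, Damron and Hanson \cite{ADH} surveys first-passage percolation, including the problem of deciding which sets are limit shapes.

H\"aggstr\"om and Meester \cite{HM} solve this problem for stationary ergodic weights: every element of $\mathcal S$ occurs. They place fast highways at a sequence of growing scales.
Auffinger and Gorski \cite{AG} extend the theorem to virtually nilpotent groups.
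Alexander and Berger \cite{AB} and Brito and Hoffman \cite{BH} construct planar ergodic models with polygonal shapes and unusual geodesics.
These works do not determine how much dependence is needed. To our knowledge, no element of $\mathcal S$ was known to be excluded even for finitely dependent weights.

For i.i.d.\ weights, the limit shape is expected to be differentiable.
Damron and Hochman \cite{DHo} give non-polygonal examples, and Auffinger and Damron \cite{AD} prove differentiability at the edge of the percolation cone.
A recent preprint by OpenAI \cite{OAI} obtains differentiability in the plane for Gamma weights.
Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapt its method to the planar corner growth model with general i.i.d.\ weights under moment conditions, and they expect the same extension in first-passage percolation.
Their proof uses a change of measure and the van den Berg--Kesten inequality. Neither tool is available under $(D_\kappa)$, where a weight may be determined by its neighbours. Our concern is the dependent case, and we claim no novelty for i.i.d.\ weights.

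Bakhtin and Dow \cite{BD} and Bakhtin and Edidin \cite{BE} prove differentiability for several continuum models. They use shear transformations of the environment, which do not act on a general lattice environment.

Several of our tools have known origins.
The highway construction follows the idea of \cite{HM}.
Stationary cocycles dominated by the passage time are used in \cite{Hoffman,DH,Krishnan}.
Deducing a convergence rate from concentration goes back to Kesten \cite{Kesten} and Alexander \cite{Alexander}.
The summation of second differences over scales in Lemma~\ref{lem:thread} is an elementary stationary analogue of Dorronsoro's estimate \cite{Dorronsoro}.
The final step resembles the principle of Aizenman, Goldstein and Lebowitz \cite{AGL} that bounded fluctuations force periodic order.

\subsection{Overview}
There are two regimes.
\begin{itemize}
\item Strong dependence regime, $\kappa\le d-1$: independent sticks with heavy-tailed lengths produce any prescribed shape.
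\item Weak dependence regime, $\kappa>d-1$: the shape can have vertices only on the coordinate axes.
\end{itemize}

Most of the work concerns the second regime.
A vertex $v$ provides a random transversal coordinate $h$ with values in $\R^{d-1}$, and a non-negative reduced cost which charges a path for every change of $h$.
We first show that there are bi-infinite paths of reduced cost zero, which we call lanes. Otherwise the cost of crossing nearly independent slabs would add up almost linearly, contradicting a polynomial convergence rate.
We then show that $h$ has bounded fluctuations. Otherwise the separation of two lanes would spread like a random walk.
Finally, mixing forces $v$ to be rational and gives a separate lane for every lattice line parallel to $v$. There is room for that many disjoint lanes only if $v$ is an axis direction.

The exponent $d-1$ has a simple source. Decoupling a slab changes the weights in a tube of width $\rho$, at distance at least of order $\rho$ from its ends, by a total of order $\rho^{d-\kappa}$. Leaving the tube costs an amount of order $\rho$.

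The results are stated in Section~\ref{sec:main}. Section~\ref{sec:prelim} develops the tools for the weak dependence regime, and Section~\ref{sec:proofs} contains the proofs of the theorems.

\section{Main results}\label{sec:main}

\subsection{Strong dependence regime}
Since $(D_\kappa)$ becomes stronger as $\kappa$ grows, it suffices to treat the critical exponent.

\begin{thm}\label{thm:strong}
Every element of $\mathcal S$ is the limit shape of an environment which is a factor of an i.i.d.\ field and satisfies $(D_{d-1})$.
\end{thm}

\subsection{Weak dependence regime}
\begin{defi}
A point $v$ with $\mu(v)=1$ is a \emph{vertex} of the limit shape if the convex set
$$
\mathcal P=\{p\in\R^d:\ p\cdot v=1,\ p\cdot x\le\mu(x)\text{ for all }x\in\R^d\}
$$
has dimension $d-1$.
\end{defi}

For polytopes this is the usual notion. In the plane, the vertices are the boundary points at which $\mu$ is not differentiable.

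\begin{thm}\label{thm:weak}
Let $\tau$ satisfy $(D_\kappa)$ with $\kappa>d-1$, and let $v$ be a vertex of its limit shape. Then $v$ is a multiple of a standard basis vector $e_j$. Moreover, almost surely every lattice line parallel to $e_j$ is a geodesic, so that $\mu(e_j)=\E\tau_{\{0,e_j\}}$.
\end{thm}

\subsection{Consequences and examples}\label{sec:examples}
Giving the constant weight $a_j$ to the edges parallel to $e_j$ yields the shape $\{x:\sum_ja_j|x_j|\le1\}$. Hence the exception for the axes is necessary, and the two theorems give the following.

\begin{cor}\label{cor}
We have $\mathcal S_\kappa=\mathcal S$ if and only if $\kappa\le d-1$.
For $\kappa>d-1$, the polytopes in $\mathcal S_\kappa$ are exactly the cross-polytopes $\{x:\sum_ja_j|x_j|\le1\}$ with $a_1,\dots,a_d>0$.
For $d=2$ and $\kappa>1$, the norm $\mu$ is continuously differentiable off the coordinate axes.
\end{cor}

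For instance, the cube $[-1,1]^d$ belongs to $\mathcal S_\kappa$ precisely when $\kappa\le d-1$.

\paragraph{Finite dependence.}
Suppose that the weights on two edge sets are independent whenever the distance between the sets exceeds a constant $r_0$. Let $\tau^i$ agree with $\tau$ on the edges farther than $r_0$ from the complement of $S_i$, and extend these restrictions independently according to their conditional laws. This verifies $(D_\kappa)$ for all $\kappa$.

\paragraph{Factors of i.i.d.\ fields.}
Let $\tau$ be an equivariant function of an i.i.d.\ field $(\xi_z)_{z\in\Z^d}$. Suppose that $\tau_e$ is within $Cr^{-\kappa}$ in $L^1$ of a function of the $\xi_z$ with $\dist(z,e)<r$. Resampling $\xi$ outside $S_i$, independently for each $i$, verifies $(D_\kappa)$.
This covers finitary factors whose coding radius has tail $O(r^{-\kappa})$. It also covers Lipschitz functions, with values in $[a,b]$, of Gaussian moving averages with kernel $O(|z|_1^{-\kappa-d/2})$.

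\begin{rem}
We do not describe all of $\mathcal S_\kappa$ for $\kappa>d-1$. For $d\ge3$, Theorem~\ref{thm:weak} makes no assertion about points with $0<\dim\mathcal P<d-1$. Both bounds $a\le\tau_e\le b$ are used in the proof.
\end{rem}

\section{Preliminaries and technical tools}\label{sec:prelim}
In this section $\tau$ satisfies $(D_\kappa)$ with $\kappa>d-1$, and $v$ is a vertex of its limit shape.
Constants $C$ may change between occurrences. They do not depend on the parameters $\eps,K,L,A,m$ introduced below, unless a subscript says so. We write $\D=\{1,2,4,\dots\}$ and $(\vartheta_n\tau)_e=\tau_{e+n}$. Whenever a point is selected from a compact set, we take the lexicographically smallest one.

Applying Definition~\ref{def:D} to two large disjoint cubes, and testing with Lipschitz functions of finitely many weights, shows that $\tau$ is mixing.

A \emph{cocycle} is a translation equivariant function $B(x,x')$ of $\tau$ with $B(x,x')+B(x',x'')=B(x,x'')$. If $|B(x,x')|\le C|x-x'|_1$, then almost surely
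\begin{equation}\label{eq:sub}
B(0,x)=\E B(0,x)+o(|x|_1).
\end{equation}
This follows from Birkhoff's theorem in rational directions together with the Lipschitz bound.
We also use that a bounded difference of two identically distributed real variables has mean zero, as one sees by truncating both.

\subsection{Extension to the continuum}
Regard the edges as unit segments and call their union the grid. Assign to a rectifiable path the integral, with respect to $\ell^1$-length, of the function equal to $\tau_e$ inside the edge $e$, to $a$ at lattice points, and to $3b$ off the grid. This function is lower semicontinuous, so minimising paths exist.
Two grid points $x,x'$ are joined in the grid by a path of length at most $2|x-x'|_1$. Excursions off the grid therefore never help, and we obtain an extension of $T^\circ$ to $\R^d$ with
$$
a|x-x'|_1\le T^\circ(x,x')\le 3b|x-x'|_1 .
$$
Let $U$ be uniform on $[0,1)^d$ and independent of $\tau$, and put
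$$
T(x,x')=T^\circ(x+U,x'+U).
$$
The field $T$ is stationary under all translations of $\R^d$, and $|T-T^\circ|\le C$. We write $T(\pi)$ for the corresponding passage time of a path $\pi$.

\subsection{Cocycles and the reduced cost}
\begin{lem}\label{lem:cocycle}
For each $p\in\mathcal P$ there is a cocycle $B_p$ with $|B_p|\le T^\circ$ and $\E B_p(0,x)=p\cdot x$ for $x\in\Z^d$.
\end{lem}
\begin{proof}
For $0<s<1$ put $\psi_s(x)=\inf_{z\in\Z^d}\{T^\circ(x,z)-s\,p\cdot(z-x)\}$. This field is stationary, and it is finite by the shape theorem. By the triangle inequality, the cocycle
$$
s\,p\cdot(x'-x)+\psi_s(x)-\psi_s(x')
$$
is at most $T^\circ(x,x')$, and by antisymmetry so is its absolute value. Its mean is $s\,p\cdot(x'-x)$. Take a weak $L^2$ limit along a sequence $s\uparrow1$.
\end{proof}

We extend $B_p$ to $\R^d$ by $B_p(0,x)=\inf_{z\in\Z^d}\{B_p(0,z)+T^\circ(z,x)\}$ and additivity. This preserves equivariance and the bound $|B_p|\le T^\circ$.

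Choose $p_0\in\mathcal P$ and linearly independent $p_1,\dots,p_{d-1}$ with $p_0\pm p_j\in\mathcal P$. Define
\begin{align*}
t(x)&=p_0\cdot x, & g^\circ&=\frac1{2(d-1)}\sum_{j=1}^{d-1}(B_{p_0+p_j}+B_{p_0-p_j}),\\
q(x)&=\frac{(p_j\cdot x)_{j=1}^{d-1}}{d-1}, & h^\circ&=\frac1{2(d-1)}\big(B_{p_0+p_j}-B_{p_0-p_j}\big)_{j=1}^{d-1}.
\end{align*}
Since $t(v)=1$ and $\ker q=\R v$, the pair $(t,q)$ is a linear coordinate system. From now on, $|x|=(t(x)^2+|q(x)|^2)^{1/2}$ with the Euclidean norm on $\R^{d-1}$, and volumes refer to these coordinates. We put $H_s=\{x:t(x)=s\}$.

Let $g,h$ be $g^\circ,h^\circ$ shifted by $U$ in the same way as $T$, and write $h(x)=h(0,x)$. By stationarity and continuity, $\E g(0,x)=t(x)$ and $\E h(x)=q(x)$ for all $x\in\R^d$.
Averaging the inequalities $T^\circ\ge\max(B_{p_0+p_j},B_{p_0-p_j})$ over $j$ shows that the \emph{reduced cost} $c=T-g$ satisfies
\begin{equation}\label{eq:cost}
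|h(x,x')|\le c(x,x')\le C|x-x'| .
\end{equation}
For a path $\pi$ from $x$ to $x'$, put $g(\pi)=g(x,x')$ and $c(\pi)=T(\pi)-g(\pi)$. Then $c(\pi)$ is non-negative, is additive under concatenation, and bounds the oscillation of $h$ along $\pi$.

For $L\ge1$ we use the stationary fields
$$
c_L(z)=\min_{z'\in H_{t(z)+L}}c(z,z'),\qquad u_L(z)=\min_{z'\in H_{t(z)+L}}T(z,z'),
$$
and $X_L(z)=z'-z$, where $z'$ attains the second minimum. The first minimum exists by \eqref{eq:sub} and \eqref{eq:cost}.

\begin{lem}\label{lem:rate}
There is $\delta\in(0,1)$ such that $\E c_L(0)\le CL^{1-\delta}$ for all $L\ge1$.
\end{lem}
\begin{proof}
\emph{Step 1: concentration.}
Choose $\gamma\in(0,1/2)$ with $d-(1-2\gamma)\kappa\le1-\gamma$, which is possible since $\kappa>d-1$. Let $x\in\Z^d$ with $|x|\le L$. For any weights in $[a,b]$, a geodesic from $0$ to $x$ has at most $CL$ edges, so it lies in a fixed box of side $CL$.

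Tile $\Z^d$ by cubes of side $r=\lceil L^{1-\gamma}\rceil$ and keep those that meet this box. Call an edge \emph{inner} if it lies in one of them, at distance at least $L^{1-2\gamma}$ from its complement. Averaging over the translates of the tiling, we find one for which the expected number of non-inner edges on a selected $\tau$-geodesic is at most $CL^{1-\gamma}$.

Apply Definition~\ref{def:D} to these cubes. Let $T'$ be the passage time from $0$ to $x$ with weights $\tau^i_e$ on the inner edges of the $i$th cube and weight $b$ on all other edges. Evaluating each geodesic with the other weights gives
$$
\E|T'-T^\circ(0,x)|\le CL^{1-\gamma}+CL^{d-(1-2\gamma)\kappa}\le CL^{1-\gamma}.
$$
Resampling one cube increases $T'$ by at most $Cr$, and it can do so only if a selected geodesic visits that cube. This geodesic visits at most $CL/r$ cubes. The Efron--Stein inequality gives $\operatorname{Var}T'\le CLr$. Hence
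$$
\E|T(0,x)-\E T(0,x)|\le CL^{1-\gamma/2}.
$$
Put $\delta=\gamma/(2d+2)$. Summing over a net of mesh $L^{1-\delta}$ and using the Lipschitz bound, we obtain
\begin{equation}\label{eq:conc}
\E\max_{x\in\R^d,\,|x|\le L}|T(0,x)-\E T(0,x)|\le CL^{1-\delta}.
\end{equation}

\emph{Step 2: the mean.}
Let $\Theta(L)=\min_{x\in H_L}\E T(0,x)$. A geodesic from $0$ to the point attaining $\Theta(2L)$ crosses $H_L$ within distance $CL$ of both its endpoints. Applying \eqref{eq:conc} around each endpoint gives $\Theta(2L)\ge2\Theta(L)-CL^{1-\delta}$. Since $\Theta(L)\le\E T(0,Lv)=L+o(L)$, iteration yields $\Theta(L)\le L+CL^{1-\delta}$. Finally,
$\E c_L(0)\le\min_{x\in H_L}\E c(0,x)=\Theta(L)-L$.
\end{proof}

\subsection{Typical levels}
The map $h\colon H_s\to\R^{d-1}$ is Lipschitz, and $h(x)=q(x)+o(|x|)$. By Brouwer's theorem it is onto. For a \emph{level} $y\in\R^{d-1}$, select $x(s,y)\in H_s$ with $h(x(s,y))=y$.

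Let $\mathbb B_R$ be the centred ball of radius $R$ in $\R^{d-1}$. Let $Q_R$ be the product of $\P$ with the uniform law for $y$ on $\mathbb B_R$, and put $\Q(\cdot)=\limsup_{R\to\infty}Q_R(\cdot)$. This set function is finitely subadditive.

\begin{lem}\label{lem:typical}
For every jointly measurable random set $Y\subset H_s$,
$$
\Q\big(x(s,y)\in Y\big)\le C\sup_{x\in H_s}\P(x\in Y).
$$
\end{lem}
\begin{proof}
With probability tending to one, $|q(x(s,y))|\le2R$ for all $y\in\mathbb B_R$. The levels in question then lie in $h(Y\cap\{|q|\le2R\})$. This set has volume at most $C\vol(Y\cap\{|q|\le2R\})$, because $h$ is Lipschitz. Now take expectations.
\end{proof}

For $\eps\in(0,1/2]$ and $K\ge1$, call $x$ \emph{$(\eps,K)$-regular} if
$$
|g(x,z)-t(z-x)|+|h(x,z)-q(z-x)|\le\eps|z-x|+K\quad\text{for all }z\in\R^d .
$$
The probability of this event does not depend on $x$. By \eqref{eq:sub}, it tends to one as $K\to\infty$.

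Given $L\ge1$ and an integer $A\ge1$, apply Definition~\ref{def:D} to the slabs
$$
S_i=\{x\in\Z^d:(i-1)L\le t(x)<iL\},\qquad1\le i\le A.
$$
Take $U,U_1,\dots,U_A$ uniform on $[0,1)^d$, independent of each other and of all weights. Let $T^i,u^i,X^i$ be the fields $T,u_L,X_L$ built from $(\tau^i,U_i)$. These triples are independent copies of $(T,u_L,X_L)$. No joint stationarity of $\tau$ and the $\tau^i$ is assumed. For a level $y$, we abbreviate $x_i=x(iL,y)$.

Let $\Sigma_i(\rho,y)$ be the sum of $|\tau_e-\tau_e^i|$ over the edges $e$ for which $e-U$ contains a point $z$ with
$$
|h(z)-y|\le\rho,\qquad(i-1)L+\eps\rho\le t(z)\le iL-\eps\rho .
$$

\begin{defi}
A level $y$ is \emph{good} if $x_0,\dots,x_A$ are $(\eps,K)$-regular and $\Sigma_i(\rho,y)\le\eps\rho$ for all $i\le A$ and all $\rho\in\D$ with $\rho\ge K$.
\end{defi}

\begin{lem}\label{lem:good}
For fixed $A$ and $\eps$, we have $\sup_{L\ge1}\Q(y\text{ is not good})\to0$ as $K\to\infty$.
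\end{lem}
\begin{proof}
Regularity is covered by Lemma~\ref{lem:typical}. For the second condition, only the finitely many $\rho\le L/\eps$ matter. With probability tending to one as $R\to\infty$, every edge that contributes for some $y\in\mathbb B_R$ lies in $\{|q|\le2R\}$. A given edge contributes to $\Sigma_i(\rho,y)$ for a set of levels of volume at most $C\rho^{d-1}$. For large $K$, the $Q_R$-expectation of $\Sigma_i(\rho,y)$ on this event is thus at most
$$
C\rho^{d-1}\sum_{n\ge\eps\rho/2}n^{-\kappa}\le C_\eps\rho^{d-\kappa}.
$$
By Markov's inequality, the second condition fails with $\Q$-probability at most $C_\eps A\sum_{\rho\in\D,\,\rho\ge K}\rho^{d-1-\kappa}$, which tends to zero.
\end{proof}

\subsection{Further lemmas on slabs}
Near a good level, the independent fields $u^i$ detect the reduced cost up to an additive constant, and the fields $X^i$ detect the displacement of the level.

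\begin{lem}\label{lem:decouple}
There is $\eps_0>0$ such that the following holds for $\eps\le\eps_0$ and every good level. For $1\le i\le A$, $z\in H_{(i-1)L}$ and $z'\in H_{iL}$, put $\eta=\eps|z-x_{i-1}|+K$ and $\beta_i=g(x_{i-1},x_i)$. Then
\begin{gather}
|z'-z-(x_i-x_{i-1})|\le C(c(z,z')+\eta),\label{eq:disp}\\
C^{-1}c_L(z)-C\eta\le u^i(z)-\beta_i\le C(c_L(z)+\eta),\label{eq:u}\\
|X^i(z)-(x_i-x_{i-1})|\le C(c_L(z)+\eta).\label{eq:X}
\end{gather}
Moreover, for $z\in H_0$ and $1\le n\le A$,
\begin{equation}\label{eq:long}
|X_{nL}(z)-(x_n-x_0)|+|h(z,z+X_{nL}(z))|\le C(c_{nL}(z)+\eps|z-x_0|+K).
\end{equation}
\end{lem}
\begin{proof}
The vectors $\zeta=z-x_{i-1}$ and $\zeta'=z'-x_i$ lie in $H_0$. Since $h(x_{i-1})=h(x_i)$, regularity and \eqref{eq:cost} give
$$
|\zeta'-\zeta|\le c(z,z')+\eps(|\zeta|+|\zeta'|)+2K,
$$
which implies \eqref{eq:disp}. Using regularity once more,
\begin{equation}\label{eq:g}
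|g(z,z')-\beta_i|\le\eps(|\zeta|+|\zeta'|)+2K\le C(\eps c(z,z')+\eta).
\end{equation}

Let $\widetilde T$ be built from $(\tau^i,U)$. Then $|\widetilde T(z,z')-T^i(z,z')|\le C$. Take an injective path $\pi$ from $z$ to $z'$, and let $\rho\in\D$ be minimal with $\rho\ge K+c(\pi)+|h(z)-y|$. Then $|h-y|\le\rho$ on $\pi$ and $\eps\rho\le C(\eps c(\pi)+\eta)$.

Suppose that $L>2\eps\rho$. Split $\pi$ at its first visit to $H_{iL-\eps\rho}$ and at its last earlier visit to $H_{(i-1)L+\eps\rho}$. On the middle piece, $T$ and $\widetilde T$ differ by at most $\Sigma_i(\rho,y)\le\eps\rho$. Call the other two pieces outer. If $L\le2\eps\rho$, regard all of $\pi$ as one outer piece.

If $w\in\pi$ and $|t(w-x_{i-1})|\le2\eps\rho$, regularity gives first $|w-x_{i-1}|\le C\rho$ and then $|g(x_{i-1},w)|\le C\eps\rho+K$. The same holds at $x_i$. Thus every outer piece $\pi'$ has $|g(\pi')|\le C(\eps\rho+K)$. It also satisfies $(a/b)T(\pi')\le\widetilde T(\pi')\le(b/a)T(\pi')$. Adding up the pieces gives
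$$
\frac ab\,c(\pi)-C(\eps\rho+K)\le\widetilde T(\pi)-g(\pi)\le\frac ba\,c(\pi)+C(\eps\rho+K).
$$
Apply the lower bound to a $\widetilde T$-geodesic and the upper bound to a $T$-geodesic. For small $\eps_0$, the terms $C\eps c$ here and in \eqref{eq:g} can be absorbed, and we get
\begin{equation}\label{eq:compare}
C^{-1}c(z,z')-C\eta\le T^i(z,z')-\beta_i\le C(c(z,z')+\eta).
\end{equation}
Minimising over $z'$ proves \eqref{eq:u}. It also shows that $c(z,z+X^i(z))\le C(c_L(z)+\eta)$, so \eqref{eq:X} follows from \eqref{eq:disp}.

The proofs of \eqref{eq:disp} and \eqref{eq:g} apply equally between $H_0$ and $H_{nL}$. There, \eqref{eq:g} gives \eqref{eq:compare} directly with $T$ in place of $T^i$. The last argument and \eqref{eq:cost} now yield \eqref{eq:long}.
\end{proof}

The next lemma concerns only the independent copies. It says that, in many successive slabs, a fixed transversal shift is unlikely to increase the passage time often unless the opposite shift sometimes decreases it. It is important that the bound covers all scales at once.

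Let $\alpha\in(0,1)$, let $m\ge1$ and $0\le j\le A-m$ be integers, and let $x\in H_{jL}$. Put
$$
\mathbb W=\{\omega\in H_0:\ q(\omega)\in m^{-1}\Z^{d-1},\ |\omega|\le5A\}.
$$
For $\rho\in\D$ and $\omega\in\mathbb W$, set $w=\rho\omega$ and $\hat z_j=x-w$. For $j<i\le j+m$, let $z_i^*$ minimise $u^i$ over the closed ball in $H_{(i-1)L}$ with centre $\hat z_{i-1}$ and radius $\rho$, and define
\begin{gather*}
\hat z_i=\hat z_{i-1}+X^i(z_i^*),\\
D_i^+=u^i(\hat z_{i-1}+w)-u^i(\hat z_{i-1}),\qquad D_i^-=u^i(\hat z_{i-1})-u^i(\hat z_{i-1}-w).
\end{gather*}
Call $x$ \emph{exceptional} if, for some $(\rho,\omega)$, we have $D_i^-\le\rho$ for all these $m$ indices and $D_i^+>2\rho$ for at least $\alpha m$ of them.

\begin{lem}\label{lem:thread}
For deterministic $x$, we have $\P(x\text{ is exceptional})\le CA^{2d+1}2^{-\alpha m}$.
\end{lem}
\begin{proof}
Fix $(\rho,\omega)$. The point $\hat z_{i-1}$ is determined by the earlier copies. Hence the pairs $(D_i^+,D_i^-)$ are independent, with the law of
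$$
(D^+,D^-)=\big(u_L(w)-u_L(0),\,u_L(0)-u_L(-w)\big).
$$
Put $\chi(\rho,\omega)=\P(D^+>2\rho,\,D^-\le\rho)$. By stationarity $D^+$ and $D^-$ have the same law, so $\P(D^-\le\rho)\le1-\chi$.

Let $E$ be the event that $D_i^-\le\rho$ for all $i$, and let $N$ count the indices with $D_i^+>2\rho$. Then $\E[s^N;E]=(\P(D^-\le\rho)+(s-1)\chi)^m$. Differentiating at $s=2$ gives $\E[N2^{N-1};E]\le m\chi$. Consequently,
\begin{equation}\label{eq:onescale}
\P(E,\,N\ge\alpha m)\le2m\,2^{-\alpha m}\chi(\rho,\omega).
\end{equation}
Let $V(w)=\E(u_L(w)-u_L(0))^2\le C|w|^2$. The parallelogram identity gives $\E(D^+-D^-)^2=4V(w)-V(2w)$. By Markov's inequality and telescoping,
$$
\sum_{\rho\in\D}\chi(\rho,\omega)\le4\sum_{\rho\in\D}\Big(\frac{V(\rho\omega)}{\rho^2}-\frac{V(2\rho\omega)}{(2\rho)^2}\Big)\le4V(\omega)\le CA^2 .
$$
It remains to sum \eqref{eq:onescale}, using $\#\mathbb W\le C(Am)^{d-1}$ and $m\le A$.
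\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Strong dependence regime}
\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $\|\cdot\|$ be the norm whose unit ball is the prescribed body.

\emph{Step 1: construction.}
For $u\in\Z^d\setminus\{0\}$, fix a lattice path $\pi_u$ from $0$ to $u$ with $|u|_1$ edges whose $k$th point is within a distance of $ku/|u|_1$ bounded in terms of $d$ only. Such a path is obtained by rounding the coordinates of the segment $[0,u]$.
Independently for all $z\in\Z^d$ and $u\ne0$, let the \emph{stick} $(z,u)$ be present with probability $|u|_1^{-2d}$. It occupies $z+\pi_u$ and has length $|u|_1$. The expected number of present sticks of length at least $r$ through a given site is
\begin{equation}\label{eq:sticks}
\sum_{|u|_1\ge r}(|u|_1+1)|u|_1^{-2d}\le Cr^{1-d}.
\end{equation}
A present stick \emph{owns} one of its sites if it is strictly longer than every other present stick through that site. Put $\tau_e=\|u\|/|u|_1$ if $e$ lies on a stick $(z,u)$ that owns both endpoints of $e$, and call such an edge fast. Put $\tau_e=b$ otherwise, with $b$ a large constant.

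Let $\tau^i$ be obtained by resampling all sticks with $z\notin S_i$, independently for each $i$. Then $\tau_e\ne\tau_e^i$ requires that, in one of the two configurations, a stick based outside $S_i$ meets $e$. By \eqref{eq:sticks}, condition $(D_{d-1})$ holds.

\emph{Step 2: lower bound.}
A site has at most one owner, so consecutive fast edges of a self-avoiding path lie on the same stick. A run of $k$ fast edges from $x$ to $x'$ therefore has weight $k\|u\|/|u|_1\ge\|x'-x\|-C_0$, where $C_0$ depends only on $d$ and the norm. Choose $b=C_0+\max_j\|e_j\|$. Every maximal run, except possibly the last, is followed by an edge of weight $b$. Hence $T^\circ(x,x')\ge\|x'-x\|-C_0$ and $\mu\ge\|\cdot\|$.

\emph{Step 3: upper bound.}
Fix $x\in\R^d$ with $|x|_1=1$ and $\eps\in(0,1/2)$. Consider the sticks with $|z|_1\le\eps r$ and $|u-rx|_1\le\eps r$. For large $r$, the sum of their probabilities lies between two positive constants depending on $\eps$. So one of them is present with probability bounded away from zero.

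By independence and \eqref{eq:sticks}, the expected total number of sites that the present ones contain but do not own is at most $C_\eps r^{2-d}\le C_\eps$. This number is therefore at most $\eps r$ with probability tending to one. Following such a stick shows that
$$
T^\circ(0,\lfloor rx\rfloor)\le r\|x\|+C\eps r
$$
with probability bounded away from zero. The shape theorem gives $\mu(x)\le\|x\|+C\eps$, and we let $\eps\to0$.
\end{proof}

\subsection{Weak dependence regime}
We return to the setting of Section~\ref{sec:prelim}.

\subsubsection{Existence of lanes}
A \emph{lane} is a map $\gamma\colon\R\to\R^d$ such that
$$
T(\gamma(s),\gamma(s'))=g(\gamma(s),\gamma(s'))=s'-s\qquad\text{for all }s\le s'.
$$
By \eqref{eq:cost}, $h$ is constant on a lane. By \eqref{eq:sub}, $\gamma(s)=sv+o(|s|)$.

\begin{pro}\label{pro:lanes}
Almost surely there is a lane.
\end{pro}
\begin{proof}
By ergodicity the probability is zero or one. Suppose that it is zero. For an interval $I=[s,s']$ and a level $y$, define
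$$
f(I,y)=\min_\pi\Big\{c(\pi)+\max_{z\in\pi}|h(z)-y|\Big\},
$$
where $\pi$ ranges over the paths from $H_s$ to $H_{s'}$. The minimum exists by compactness. It is non-decreasing in $I$, and
\begin{equation}\label{eq:fc}
f([s,s+L],y)\le2c_L(x(s,y))\le CL .
\end{equation}

\emph{Step 1: for every $K_0$, we have $\Q(f([0,L],y)\le K_0)\to0$ as $L\to\infty$.}
Otherwise, by monotonicity, this quantity is at least some $\theta>0$ for all $L$. Let $\mathcal L_n$ be the set of points $z$ lying on a path from $H_{t(z)-n}$ to $H_{t(z)+n}$ of reduced cost at most $1/n$. These sets are stationary and decrease with $n$.

Take $L=2nN$ with an integer $N\ge2K_0n$. If $f([0,L],y)\le K_0$, an optimal path crosses at least half of the $N$ successive slabs of thickness $2n$ at cost at most $1/n$ each. Hence there is a deterministic $s$ such that, with $\Q$-probability at least $\theta/2$, some $z\in\mathcal L_n\cap H_s$ has $|h(z)-y|\le K_0$.

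By Lemma~\ref{lem:typical}, we can choose $K$, independently of $n$, so that $x(s,y)$ is $(1/2,K)$-regular outside an event of $\Q$-probability at most $\theta/4$. Regularity gives $|z-x(s,y)|\le2(K_0+K)$. A second application of Lemma~\ref{lem:typical} yields
$$
\P\big(\dist(0,\mathcal L_n)\le2(K_0+K)\big)\ge\theta/C\qquad\text{for all }n.
$$
With positive probability all these events occur. Parametrise the corresponding paths by passage time, with parameter $0$ near the origin. They are $1$-Lipschitz for $T$, and the increment of $g$ on $[s,s']$ is at least $s'-s-1/n$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a lane. This contradicts our assumption.

\emph{Step 2: choice of parameters.}
With $\delta$ from Lemma~\ref{lem:rate}, choose $\alpha>0$ such that $(1-2\alpha)^3>1-\delta/2$, and an integer $k\ge5/\alpha$. Let $m$ be a large integer, and put $A=m^k$ and $\eps=1/A$. Write
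$$
f=f([0,AL],y),\qquad f_i=f([(i-1)L,iL],y).
$$
Let $G$ be the event that $y$ is good, that none of $x_0,x_m,\dots,x_{A-m}$ is exceptional, and that $f\ge AK$. By Lemmas~\ref{lem:typical} and~\ref{lem:thread}, the second requirement fails with $\Q$-probability at most $CA^{2d+2}2^{-\alpha m}$, which is small for large $m$. We fix $m$ first, then $K$ by Lemma~\ref{lem:good}, and then use Step~1. This gives $\Q(G^c)\le\alpha$ for all large $L$.

\emph{Step 3: on $G$, at most $2\alpha A$ indices satisfy $f_i>m^4f/A$.}
Call these indices costly. Let $\rho\in\D$ satisfy $m^3f/A\le\rho<2m^3f/A$. Take a path attaining $f$, let $z_i$ be its first point on $H_{iL}$, and put $d_i=c(z_{i-1},z_i)$. Then $\sum_id_i\le f$, and regularity gives $|z_i-x_i|\le2(f+K)\le4f$.

Divide the indices into consecutive blocks of size $m$. The blocks on which $\sum d_i>\rho/m$ contain at most $A/m\le\alpha A$ indices altogether. It suffices to show that every other block $\{j+1,\dots,j+m\}$ has fewer than $\alpha m$ costly indices.

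Choose $\omega\in\mathbb W$ such that $w=\rho\omega$ is within $C\rho/m$ of $x_j-z_j$. Run the construction preceding Lemma~\ref{lem:thread} with $x=x_j$. We claim that
\begin{equation}\label{eq:track}
|\hat z_i-z_i|+|\hat z_i+w-x_i|\le C\rho/m\qquad(j\le i\le j+m).
\end{equation}
This holds for $i=j$. All points to which we apply Lemma~\ref{lem:decouple} are within $Cf$ of the corresponding $x_{i-1}$, so $\eta\le Cf/A\le C\rho/m^3$.

Suppose that $|\hat z_{i-1}-z_{i-1}|\le\rho$. Then $u^i(z_i^*)\le u^i(z_{i-1})$. Since $c_L(z_{i-1})\le d_i$, inequality \eqref{eq:u} gives $c_L(z_i^*)\le C(d_i+\rho/m^3)$. By \eqref{eq:X} and \eqref{eq:disp}, both $\hat z_i-\hat z_{i-1}$ and $z_i-z_{i-1}$ are within $C(d_i+\rho/m^3)$ of $x_i-x_{i-1}$. These errors sum to at most $C\rho/m$ over the block. For large $m$, the accumulated error stays below $\rho$, so induction proves \eqref{eq:track}.

Now use \eqref{eq:u}, \eqref{eq:track} and the Lipschitz continuity of $u^i$. For every index in the block,
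$$
u^i(\hat z_{i-1})\le\beta_i+C\rho/m,\qquad u^i(\hat z_{i-1}-w)\ge\beta_i-C\rho/m .
$$
If $i$ is costly, then $c_L(x_{i-1})\ge f_i/2>m\rho/4$ by \eqref{eq:fc}, and therefore
$$
u^i(\hat z_{i-1}+w)\ge\beta_i+m\rho/C-C\rho/m .
$$
For large $m$, we conclude that $D_i^-\le\rho$ throughout the block and that $D_i^+>2\rho$ at every costly index. As $x_j$ is not exceptional, the block has fewer than $\alpha m$ costly indices.

\emph{Step 4: contradiction.}
Put
$$
M(L)=\liminf_{R\to\infty}\E_{Q_R}\log(1+f([0,L],y)).
$$
The field $y\mapsto f([s,s+L],h(sv)+y)$ has the same law as $y\mapsto f([0,L],y)$. Both $f$ and $h(sv)$ are bounded for fixed $s$ and $L$. Hence replacing $[0,L]$ by $[s,s+L]$ changes the expectation above by $o(1)$ as $R\to\infty$.

We always have $f_i\le f$. On $G$, every index that is not costly satisfies $(1+f)/(1+f_i)\ge A/(2m^4)\ge A^{1-\alpha}$. Thus
$$
\log(1+f)-\frac1A\sum_{i=1}^A\log(1+f_i)\ge\mathbf 1_G\,(1-2\alpha)(1-\alpha)\log A .
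$$
It follows that $M(AL)\ge M(L)+(1-2\alpha)^3\log A$ for all large $L$. By iteration, $\limsup_L M(L)/\log L\ge(1-2\alpha)^3$.

On the other hand, \eqref{eq:fc} and Lemmas~\ref{lem:rate} and~\ref{lem:typical} give
$$
\Q\big(f([0,L],y)>L^{1-\delta/2}\big)\le CL^{-\delta/2}.
$$
Together with $f([0,L],y)\le CL$, this implies $\limsup_LM(L)/\log L\le1-\delta/2$. This contradicts the choice of $\alpha$.
\end{proof}

\subsubsection{Bounded transversal fluctuations}
We use the following case of a theorem of Moore and Schmidt \cite{MS}. If $B$ is a real cocycle over an ergodic probability preserving action of $\Z^d$, and the family $(B(0,x))_{x\in\Z^d}$ is tight, then $B(0,x)=\psi\circ\vartheta_x-\psi$ for a measurable real function $\psi$.

\begin{pro}\label{pro:rigid}
There is a stationary field $\psi(x)=\psi(\vartheta_x\tau)$ with values in $\R^{d-1}$ such that $h^\circ(0,x)=q(x)+\psi(x)-\psi(0)$ for all $x\in\Z^d$.
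\end{pro}
\begin{proof}
Let $\ell(z)$ be the distance from $z$ to the union of all lanes. This field is finite, stationary and Lipschitz. Applying \eqref{eq:sub} to the increments of its unshifted version gives $\ell(z)=o(|z|)$. Moving to a nearby lane and following it shows that $c_L(z)\le C\ell(z)$ for every $L$.

Call a good level \emph{very good} if $\ell(z)\le\eps|z-x_i|+K$ for all $z$ and all $0\le i\le A$. By Lemma~\ref{lem:typical}, Lemma~\ref{lem:good} remains valid for very good levels. At such a level, \eqref{eq:X} and \eqref{eq:long} hold without the terms $c_L(z)$ and $c_{nL}(z)$. We use them in this form.

\emph{Step 1: very good levels near two given points.}
We claim that for all $A$ and $\eps\le\eps_0$ there is $K$ with the following property. For all $L\ge1$ and $w\in H_0$ there is a deterministic $z\in H_0$ such that, with probability at least $1-\eps$, there are very good levels $y,y'$ whose points $x_i,x_i'$ satisfy
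\begin{equation}\label{eq:anchor}
|x_0-z|+|x_0'-z-w|\le CK .
\end{equation}

Choose $K_0$ so that a given point is $(1/2,K_0)$-regular with probability at least $1-\eps/4$. Call $z\in H_0$ \emph{lost} if it is $(1/2,K_0)$-regular and no level within distance $1$ of $h(z)$ is very good. For a fixed $y$, the set of $(1/2,K_0)$-regular points $z\in H_0$ with $|h(z)-y|\le1$ has diameter at most $4+2K_0$. Since $|h(z)|\le C|z|$, Fubini's theorem gives
$$
\vol\{z\text{ lost}:|z|\le R\}\le CK_0^{d-1}\vol\{y\in\mathbb B_{CR}:y\text{ is not very good}\}.
$$
We can thus choose $K$, independently of $L$, so that the average of $\P(z\text{ is lost})$ over $|z|\le R$ is at most $\eps/8$ for large $R$. Then some $z$ satisfies $\P(z\text{ is lost})+\P(z+w\text{ is lost})\le\eps/2$. With probability at least $1-\eps$, there are very good levels within distance $1$ of $h(z)$ and of $h(z+w)$. Regularity of $x_0$ and $x_0'$ gives \eqref{eq:anchor}.

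Put $\Delta(L,w)=X_L(w)-X_L(0)$. Take $A=1$, and apply \eqref{eq:long} for the level $y$ at both $z$ and $z+w$. By stationarity, we obtain that
\begin{equation}\label{eq:tight}
\big(h(0,X_L(0))\big)_{L\ge1}\ \text{ is tight},
\end{equation}
and that $(\Delta(L,w))_{L\ge1}$ is tight for each fixed $w\in H_0$.

\emph{Step 2: the family $(\Delta(L,w))_{L\ge1,\,w\in H_0}$ is tight.}
Fix $\theta\in(0,1/100]$. Choose $A$ so that a binomial variable with parameters $A$ and $\theta$ is at least $64^2$ with probability at least $1/2$. For $w\in H_0$, let
$$
s=\inf\{r\ge0:\ \P(|\Delta(L,w)|>r)\le\theta\text{ for all }L\ge1\}.
$$
This is finite by Step~1, and we have to bound it uniformly in $w$. Assume that $s>0$, and choose $L$ with $\P(|\Delta(L,w)|>s/2)>\theta$.

Let $\eps$ be specified below in terms of $A$ only, and take $K$ and $z$ from Step~1. Define
$$
\hat z_0=z,\quad\hat z_i=\hat z_{i-1}+X^i(\hat z_{i-1}),\quad\Delta_i=X^i(\hat z_{i-1}+w)-X^i(\hat z_{i-1}).
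$$
Then $\Delta_1,\dots,\Delta_A$ are independent copies of $\Delta(L,w)$. Hence $\Gamma=(\sum_i|\Delta_i|^2)^{1/2}$ is at least $32s$ with probability at least $1/2$.

On the event in Step~1, inequalities \eqref{eq:X} and \eqref{eq:anchor} give $|\hat z_i-x_i|\le C_AK$ by induction. Put $W_i=x_i'-x_i-w$, so that $|W_0|\le CK$. Applying \eqref{eq:X} to $y$ at $\hat z_{i-1}$ and to $y'$ at $\hat z_{i-1}+w$, we find
$$
|W_i-W_{i-1}-\Delta_i|\le C\eps|W_{i-1}|+C_AK .
$$
This first gives $\max_i|W_i|\le C_A(\Gamma+K)$. Summing it and using \eqref{eq:long} for both levels, we obtain, for $1\le n\le A$,
\begin{equation}\label{eq:walk}
\Big|X_{nL}(z+w)-X_{nL}(z)-\sum_{i=1}^n\Delta_i\Big|\le C_A(\eps\Gamma+K).
\end{equation}
The constant does not depend on $\eps$. We take $\eps=\min\{\eps_0,1/100,1/(8C_A)\}$.

Let $J$ be an independent uniformly chosen subset of $\{1,\dots,A\}$, and put $\Xi=\sum_{i\in J}\Delta_i-\sum_{i\notin J}\Delta_i$. Given the $\Delta_i$, the second moment of $|\Xi|$ is $\Gamma^2$ and the fourth is at most $3\Gamma^4$. By the Paley--Zygmund inequality, $|\Xi|\ge\Gamma/2$ with conditional probability at least $3/16$. By symmetry, $|\sum_{i\in J}\Delta_i|\ge\Gamma/4$ with conditional probability at least $3/32$. Exchangeability now gives a deterministic $n\in\{1,\dots,A\}$ with
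$$
\P\Big(\Big|\sum_{i=1}^n\Delta_i\Big|\ge\frac\Gamma4,\ \Gamma\ge32s\Big)\ge\frac3{64}.
$$
By \eqref{eq:walk} and stationarity, $|\Delta(nL,w)|\ge4s-C_AK$ with probability at least $3/64-1/100>\theta$. But $\P(|\Delta(nL,w)|>2s)\le\theta$. Therefore $s\le C_AK/2$, and this bound does not depend on $w$.

\emph{Step 3: from tightness to a coboundary.}
By recurrence of rotations of $\R^d/\Z^d$, there are $w_k\in H_0$ with $|w_k|\to\infty$ and $\dist(w_k,\Z^d)\to0$. A measurable stationary field is continuous in probability. Since $\tau$ is mixing, the pair $(X_L(0),X_L(w_k))$ therefore converges in law, for fixed $L$, to two copies of $X_L(0)$ that are conditionally independent given $U$. By Step~2, the differences of these copies form a tight family indexed by $L$.

Let $n_L\in\Z^d$ be the rounded vector of conditional medians, given $U$, of the coordinates of $X_L(0)$. The symmetrisation inequality shows that $X_L(0)-n_L$ is tight. Thus $n_L$ is independent of $\tau$, we have $|n_L|\to\infty$ in probability, and $h^\circ(0,n_L)$ is tight by \eqref{eq:tight}.

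For $x\in\Z^d$, additivity gives
$$
h^\circ(0,x)-h^\circ(n_L,n_L+x)=h^\circ(0,n_L)-h^\circ(x,x+n_L).
$$
The right-hand side is tight jointly in $x$ and $L$. Let $L\to\infty$ and use mixing. We find that the difference of two independent copies of $h^\circ(0,x)$ is tight in $x$. By symmetrisation again, $h^\circ(0,x)-\bar h(x)$ is tight for suitable constants $\bar h(x)$.

By additivity, the constants $\bar h(x+x')-\bar h(x)-\bar h(x')$ form a tight family, so they are bounded. Hence $\bar h(x)-2^{-n}\bar h(2^nx)$ is bounded uniformly in $x$ and $n$. By \eqref{eq:sub}, $2^{-n}\bar h(2^nx)\to q(x)$. Consequently $h^\circ(0,x)-q(x)$ is tight, and the theorem of Moore and Schmidt applies to each coordinate.
\end{proof}

\subsubsection{Counting the lanes}
\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We undo the shift by $U$, so that lanes are defined by $T^\circ$ and $g^\circ$.

\emph{Step 1: lanes are lattice paths.}
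If a lane is off the grid during $(s,s')$, then $s'-s\ge3b|\gamma(s')-\gamma(s)|_1$. A finite excursion is impossible, since $T^\circ(x,x')\le2b|x-x'|_1$ for grid points. An infinite excursion is impossible, since $T^\circ(x,x')\le b|x-x'|_1+C$ for all points. So a lane is a self-avoiding lattice path. Along it $h^\circ(0,\cdot)$ is constant, and $g^\circ(0,\cdot)$ increases by $\tau_e$ on each edge $e$.

By Proposition~\ref{pro:rigid}, the quantity $q(x)+\psi(x)=h^\circ(0,x)+\psi(0)$ is constant along a lane. We call it the \emph{label} of the lane. Let $Z(\tau)\subset\R^{d-1}$ be the set of labels. It is non-empty by Proposition~\ref{pro:lanes}, and
\begin{equation}\label{eq:labels}
Z(\vartheta_n\tau)=Z(\tau)-q(n),\qquad n\in\Z^d .
\end{equation}

\emph{Step 2: an upper bound for the number of labels.}
Let $N_r$ be the number of sites in the cylinder $\{0\le t\le r,\ |q|\le r\}$. For each label in $\mathbb B_r$, choose a lane with that label and keep the segment formed by its sites with $0\le g^\circ(0,x)\le r$. These segments are disjoint, because their labels differ. By \eqref{eq:sub}, they lie within distance $o(r)$ of the cylinder and have displacement $rv+o(r)$, uniformly over the labels. Each has at least $(1-o(1))r|v|_1$ sites. Hence, almost surely,
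\begin{equation}\label{eq:count}
\#(Z\cap\mathbb B_r)\le(1+o(1))\frac{N_r}{r|v|_1}.
\end{equation}
In particular, $Z$ is locally finite.

\emph{Step 3: the set of labels is deterministic.}
By recurrence on the torus, there are $n_k\in\Z^d$ with $|n_k|\to\infty$ and $\dist(n_k,\R v)\to0$. Thus $q(n_k)\to0$. For a continuous function $\varphi$ with compact support, put $Y=\sum_{y\in Z}\varphi(y)$. By \eqref{eq:labels}, $Y\circ\vartheta_{n_k}\to Y$ almost surely. Mixing then shows that $Y$ is independent of itself, hence constant. Using countably many $\varphi$, we see that $Z$ is deterministic.

\emph{Step 4: conclusion.}
By \eqref{eq:labels}, the locally finite set $Z$ contains a coset of the group $q(\Z^d)$. This group is therefore discrete, and so it has rank $d-1$. Hence $\ker q$ contains a primitive vector $v_0=t_0v$ of $\Z^d$ with $t_0>0$. The sites above each point of $q(\Z^d)$ have spacing $t_0$ in the coordinate $t$. It follows that
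\begin{equation}\label{eq:lower}
\#(Z\cap\mathbb B_r)\ge(1-o(1))\frac{t_0N_r}{r}.
\end{equation}
Comparison with \eqref{eq:count} gives $|v_0|_1=t_0|v|_1\le1$. Thus $v_0=\pm e_j$ for some $j$.

Each segment in Step~2 now makes at least $(1-o(1))r/t_0$ steps equal to $v_0$. By \eqref{eq:lower}, all but $o(N_r)$ sites $x$ of the cylinder satisfy
$$
\tau_{\{x,x+v_0\}}=g^\circ(x,x+v_0).
$$
Taking expectations and using stationarity, we see that this identity holds almost surely at every site. Since $g^\circ\le T^\circ$, every lattice line parallel to $e_j$ is a geodesic. The ergodic theorem gives $\mu(e_j)=\E\tau_{\{0,e_j\}}$.
\end{proof}

\end{document}
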